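# Arbitrarily weak dilution is relevant for the three-dimensional self-avoiding walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $p<1$, the quenched connective constant of bond percolation on $\mathbb Z^3$ is strictly smaller than the annealed one. This was conjectured by Lacoin, following a prediction of Le Doussal and Machta. The proof assumes nothing about the critical exponents of the self-avoiding walk.

## 1. Introduction

Let $c_N$ be the number of $N$-step self-avoiding walks from the origin of $\mathbb Z^d$, and let $\mu=\lim c_N^{1/N}$. Let $Z_N$ be the number of these walks that are open in bond percolation with parameter $p$, so that $\mathbb EZ_N=p^Nc_N$.

Lacoin [7] showed that $\mu(p)=\limsup Z_N^{1/N}$ is almost surely constant on the event that the origin lies in the infinite cluster, and that $\mu(p)\le p\mu$. The following is known about strictness; see also [3] and [5, §2.3].

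- For $d=2$ the inequality is strict for all $p\in(p_c,1)$ (Lacoin [7]).
- For large $d$ it is strict when $p$ is close to $p_c$ (Lacoin [8]).
- For $d=3$, Le Doussal and Machta [9] predicted that any dilution is relevant, and Lacoin [7, 8] conjectured that $\mu(p)<p\mu$ for all $p<1$.

To my knowledge, the best result towards this conjecture is conditional. If the undiluted walk has displacement exponent less than $2/3$, then $Z_N/\mathbb EZ_N\to0$ in probability [7, Prop. 3.1]. This conclusion does not separate the two constants. The hypothesis is also far from known: the best displacement bound is $N/\exp(c\log^*N)$ [1], which quantifies [4].

We prove the conjecture.

**Theorem 1.** *Let $d=3$. For every $p\in(0,1)$ there is $c>0$ such that almost surely $Z_N\le e^{-cN}\mathbb EZ_N$ for all large $N$. In particular, $\mu(p)<p\mu$ for all $p\in(p_c,1)$.*

Theorem 1 follows from a result about the undiluted lattice. Write $B_r=[-r,r]^3\cap\mathbb Z^3$, and give a walk or polygon with $l$ edges the weight $w=\mu^{-l}$.

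**Theorem 2.** *There are no $\lambda\in(0,1]$ and $C<\infty$ such that, for all $n\ge2$,*
$$\sum_{P,P'\subset B_n}w(P)w(P')(1+\lambda)^{\#(P\cap P')}\le n^C.\tag{$\star$}$$
*The sum is over pairs of self-avoiding polygons, and $\#(P\cap P')$ is the number of common vertices.*

**Method.** We start from Nitzschner's idea for directed polymers on percolation clusters [12]. He shows that the path cannot avoid certain rare traps, and that a change of measure inside a trap gains more than the rarity of the trap costs. A related argument for simple random walk appears in [2].

Nitzschner's traps are tubes in the cluster. Ours are polygons grafted onto the walk, and we force their occurrence by a quantitative form of Kesten's pattern argument [6]. Section 2 shows that such traps prove Theorem 1 unless $(\star)$ holds.

Sections 3–7 refute $(\star)$. Applied to traps made of many dilute strands, $(\star)$ yields a stationary walk with a square-summable two-point function. In three dimensions such a walk travels at least about $N^{2/3}$ in $N$ steps. Square-summability also lets us glue walks at bounded cost, and this forces the displacement below $N^{0.6}$. The argument gives no explicit value of $c$.

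**Conventions.** From now on $d=3$. Walks and polygons are self-avoiding. A *curve* is a nearest-neighbour path, open or closed, that may intersect itself. Families are counted up to translation unless a position is specified, and $w(\mathcal F)$ is the total weight of a family $\mathcal F$. Distances use the sup norm $\|\cdot\|$ unless stated otherwise. The *height* of a vertex is its first coordinate. Constants $c,C$ may depend on $p$ and on the constants in $(\star)$.

Let $q_n$ be the number of $n$-edge polygons. We use the classical bounds of Hammersley, Welsh and Kesten [11, §§3.1–3.2]:
$$\mu^n\le c_n\le e^{C\sqrt n}\mu^n,\qquad q_n\le C\mu^n,\qquad q_n\ge n^{-C}\mu^n\text{ for infinitely many }n.\tag{1.1}$$
The last follows from $\sum b_n\mu^{-n}=\infty$ and $q_{2n+2}\ge cn^{-C}b_n^2$, where $b_n$ counts bridges.

## 2. Traps

We first give a joining lemma in the spirit of Madras [10].

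**Lemma 2.1.** *There is a constant $R$ with the following property. Let a walk $\gamma$ and a polygon $P$ be at $\ell^1$-distance $2R$. Let $o$ be at $\ell^1$-distance $R$ from both, and more than $R+1$ from the endpoints of $\gamma$. Then $\gamma$ and $P$ can be merged into one walk by changing only edges within $\ell^1$-distance $R+1$ of $o$.*

*Proof.* Use $\ell^1$-distances and take $o=0$. Let $\Gamma$ be either curve, and let $S$ be the set of its vertices of norm $R$. Pick $v\in S$. By symmetry, assume $v_1\ge R/3$. Each $s\in S$ has two $\Gamma$-neighbours, both of norm $R+1$. We claim that one of the following occurs within distance $R/10$ of $v$.

1. Some $t$ has both its $\Gamma$-neighbours in $S$. In this case delete $t$.
2. Some edge $st$ of $\Gamma$, with $s\in S$, has $t-e_1\notin\Gamma$. In this case replace $st$ by the edge from $t$ to $t-e_1$.

If neither occurs, each $s\in S$ near $v$ produces two points $t-e_1\in S$, and different $s$ produce different points. Then $S$ has at least $2^j$ points within distance $2j$ of $v$, for all $j\le R/30$. This is impossible for large $R$.

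We have thus opened each curve, leaving two loose ends of norm $R$. From the two ends, disjoint straight paths of three steps lead to the ball of radius $R-3$. After any one vertex is deleted, the remaining vertices of that ball are still connected within the ball of radius $R-1$. By Menger's theorem, two disjoint paths through the latter ball join the ends of $\gamma$ to those of $P$. ∎

**Proposition 2.2.** *If the conclusion of Theorem 1 fails for some $p$, then $(\star)$ holds for some $\lambda$ and $C$.*

*Proof.* Fix a large $n$ and put
$$W=\sum_{P\subset B_n}w(P)p^{-|P|}\mathbf 1\{P\text{ is open}\}.$$
By (1.1), $\mathbb EW\le n^C$. Let $\mathcal A$ be a nonempty increasing event on the edges of $B_n$, and let $\alpha=\mathbb P(\mathcal A)\ge p^{Cn^3}$. We first prove
$$s:=\mathbb E[W;\mathcal A]=\sum_Pw(P)\,\mathbb P(\mathcal A\mid P\text{ open})\le n^C\alpha^{1/3}.\tag{2.1}$$

*Step 1: favourable places are rare along every walk.* Let $L=n^4$. Call $z$ *rich* if either

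- a translate of $\mathcal A$ occurs on a translate of $B_n$ inside $z+B_L$; or
- the number of open edges in $z+B_L$ exceeds its mean by $c_1n^9$, where $c_1$ is a small constant.

The second event has probability at most $e^{-cn^6}\le\alpha$. Hence $\mathbb P(z\text{ rich})\le n^C\alpha$. Let $\rho(\gamma)$ be the number of rich vertices within distance $L$ of $\gamma$.

Tile space by blocks of side $\ell=\lceil\alpha^{-1/3}\rceil$. For large $N$, the $L$-neighbourhood of any $N$-step walk from $0$ is covered by a connected set of $m=\lceil n^CN/\ell\rceil$ blocks. There are at most $e^{Cm}$ such sets. Each splits into $(2L+1)^3$ classes of vertices that are rich independently, and each class contains at most $n^Cm$ rich vertices on average. By Chernoff's bound and Borel–Cantelli, almost surely for all large $N$,
$$\rho(\gamma)\le aN\quad\text{for every $N$-step walk $\gamma$ from }0,\qquad a=n^C\alpha^{1/3}.$$
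Set
$$\Xi_N=\sum_{|\gamma|=N}w(\gamma)\,\mathbb P(\rho(\gamma)\le aN\mid\gamma\text{ open}).$$
If $\Xi_N$ decayed exponentially, Markov's inequality and Borel–Cantelli would give the conclusion of Theorem 1. So it does not.

*Step 2: inserting traps.* On each $N$-step walk $\gamma$, fix $\lceil bN\rceil$ vertices $z$, called *sites*, whose cubes $z+B_L$ are disjoint and miss the endpoints of $\gamma$. We can take $b=cL^{-3}$. If $a>b/2$, then (2.1) is trivial. Otherwise choose $k=\lfloor aN\rfloor$ sites and operate at each one as follows, obtaining a walk $\gamma'$.

Suppose $z+B_{L/2}$ contains a translate of $B_{2n}$ missed by $\gamma$. Choose any polygon $P\subset B_n$ and translate it there. Slide it towards $z$ until its $\ell^1$-distance from $\gamma$ is $2R$, and apply Lemma 2.1. This multiplies the weight by at least $cw(P)$. Since $\mathcal A$ is increasing and at most two edges of $P$ are removed,
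$$\mathbb P(z\text{ rich}\mid\gamma'\text{ open})\ge p^2\,\mathbb P(\mathcal A\mid P\text{ open}).$$

If there is no such translate, then $\gamma$ has at least $cn^9$ edges in $z+B_L$. We change nothing, and $\mathbb P(z\text{ rich}\mid\gamma'\text{ open})\ge1/2$.

In both cases, the weight factor times the probability of richness, summed over the choices at $z$, is at least $n^{-C}s$.

Outside the chosen cubes, the environment has the same law given that $\gamma$ is open as given that $\gamma'$ is open. Changes inside these cubes alter $\rho$ by at most $CL^3k$. Therefore
$$\mathbb P\big(\rho(\gamma')\le C'L^3k,\text{ all chosen sites rich}\mid\gamma'\text{ open}\big)\ge\mathbb P(\rho(\gamma)\le aN\mid\gamma\text{ open})\prod_z\mathbb P(z\text{ rich}\mid\gamma'\text{ open}).$$
Given $\gamma'$ and the chosen sites, the operations can be undone in at most $n^{Ck}$ ways. Multiply the last inequality by $w(\gamma')$, sum over all choices, and use (1.1). This gives
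$$\Xi_N\binom{\lceil bN\rceil}{k}(n^{-C}s)^k\le e^{o(N)}n^{Ck}\binom{C'L^3k}{k}.$$
Thus $\Xi_N\le e^{o(N)}(n^Ca/s)^k$, which proves (2.1).

*Step 3: a second moment.* Taking $\mathcal A=\{W\ge u\}$ gives $\mathbb E[W;W\ge u]\le n^Cu^{-1/3}$. Hence $\mathbb EW^{5/4}\le n^C$.

Let $T_\theta$ be the noise operator that resamples each edge with probability $1-\theta$. Hypercontractivity [13, Ch. 10] gives $\theta=\theta(p)>0$ such that $\|T_\theta W\|_2\le\|W\|_{5/4}$. Expanding the left side gives $(\star)$ with common edges in place of common vertices, and with parameter $\lambda'=\theta^2(1-p)/p$. Equivalently,
$$\sum_E\lambda'^{\,\#E}\,w(\{P:P\supset E\})^2\le n^C,$$
where $E$ runs over sets of edges.

A polygon containing a set $S$ of even vertices contains one of the $6^{\#S}$ edge sets formed by choosing an edge at each vertex of $S$. Each such edge set determines $S$. By Cauchy–Schwarz, $(\star)$ holds for common even vertices with parameter $\lambda'/6$. The same is true for odd vertices. One more application of Cauchy–Schwarz gives $(\star)$. ∎

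It remains to prove Theorem 2.

## 3. Removing intersections

A vertex is *multiple* for a family of curves if it is visited more than once in total.

**Lemma 3.1.** *Let $b\ge10$ be an integer. Let $\Lambda$ be a rectangular box containing no endpoint of a curve and no entire curve. Suppose that at most $b^2/10$ vertices of $\Lambda$ are visited, and that all multiple vertices in $\Lambda$ are at distance more than $3b$ from $\Lambda^c$. Then the arcs in $\Lambda$ can be replaced by arcs in $\Lambda$ with the same endpoints, so that $\Lambda$ contains no multiple vertex.*

*Proof.* Assume $\Lambda$ contains a multiple vertex. One of its $b$ outermost layers has $k\le b/10$ visited vertices. Shrink $\Lambda$ so that this is its outer layer, and let $\mathcal T$ be the set of these $k$ vertices.

At a multiple vertex, place a translate of
$$Q=\{0,\dots,k\}\times\{0,1\}\times\{-k,\dots,0\}.$$
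Call its vertices $(i,0,0)$ *ports*. Any disjoint pairs of ports can be joined by disjoint paths in $Q$: the $j$th pair descends to depth $j$ and is connected through the plane $x_2=1$.

Delete the other vertices of $Q$ from $\Lambda$. In the remaining graph, let $\mathcal C$ be a minimum vertex cut between $\mathcal T$ and the ports. Since $\#\mathcal C\le k$, one of the $b$ outermost layers, say $\Sigma$, misses $\mathcal C$. So does one of the $k+1$ rays from the ports in direction $e_3$. As $\Sigma$ is connected, the set $O$ of vertices reachable from $\mathcal T$ without meeting $\mathcal C$ lies strictly outside $\Sigma$.

By Menger's theorem there are disjoint paths from the vertices of $\mathcal C$ to the ports. They avoid $O$, and we stop each at its first port.

Leave unchanged every arc that visits $\mathcal C$ at most once. For any other arc, keep the part up to its first visit to $\mathcal C$ and the part from its last visit. Join these two parts through their Menger paths and $Q$. Everything retained lies in $O\cup\mathcal C$ and outside $\Sigma$, where there were no multiple vertices. So the new arcs are disjoint and self-avoiding. ∎

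**Lemma 3.2.** *There is a constant $m_*$ with the following property. Consider closed curves of diameter greater than $2r_*$, with set of multiple vertices $D$. Suppose each $z\in D$ has an integer $m(z)\in[m_*,r_*/3]$ such that, for all integers $r\in[m(z),r_*]$,*
$$z+B_r\text{ receives at most }r^{7/4}\text{ visits},\qquad\#(D\cap(z+B_r))\le r^{1/20}.\tag{3.1}$$
*Then Lemma 3.1, applied in disjoint boxes, turns the curves into disjoint polygons. Each box contains some $z\in D$ for which it lies in $z+B_{2m(z)}$.*

*Proof.* For $S\subset D$, put $m=m(S)=\max_Sm(z)$ and $b=\lceil m^{0.9}\rceil$. Let $\Lambda(S)$ be the bounding box of $S$, enlarged by $3b$ on every side. Start from the partition of $D$ into singletons, and merge two classes whenever their boxes intersect.

Inductively, each coordinate projection of a class has gaps at most $6b$, and the class has diameter at most $m$. The gap bound is clearly preserved by a merger. The merged class has diameter at most $3m$, so by (3.1) it has at most $(3m)^{1/20}$ points. Its diameter is therefore at most $6b(3m)^{1/20}\le m$.

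The final boxes are disjoint. Each receives at most $(2m)^{7/4}\le b^2/10$ visits, so Lemma 3.1 applies. ∎

## 4. Traps made of many strands

**From now on we assume $(\star)$ and seek a contradiction.**

**Lemma 4.1.** *Let $X,X'$ be independent, identically distributed subsets of $\mathbb Z^3$ with $\mathbb E(1+\lambda)^{\#(X\cap X')}\le e^{2t}$.*

(a) *The same bound holds with $X'$ replaced by any fixed translate.*

(b) *For finitely supported $\phi\ge0$ and $y>0$,*
$$\mathbb P\Big(\sum_{x\in X}\phi(x)>y\|\phi\|_2\Big)\le e^{t-cy^2}.$$

(c) *Let $\mathbf P_0$ be the law of independent uniform signs $(\varepsilon_x)$. Under $\mathbf P_1$, first sample $X$, and then sample independent signs with means $\sqrt\lambda\,\mathbf 1_X(x)$. Then $\mathbf P_1(\mathcal E)\le e^t\mathbf P_0(\mathcal E)^{1/2}$ for every event $\mathcal E$ depending on finitely many signs.*

*Proof.* We may restrict $X$ to a large box. The density
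$$\frac{d\mathbf P_1}{d\mathbf P_0}=\mathbb E_X\prod_{x\in X}(1+\sqrt\lambda\,\varepsilon_x)$$
has $L^2$ norm at most $e^t$. Pairing it with a translate of itself gives (a), and pairing it with $\mathbf 1_{\mathcal E}$ gives (c).

For (b), take independent standard Gaussians $\xi_x$ and put $\beta^2=\log(1+\lambda)$. Then $\mathbb E_X\prod_{x\in X}e^{\beta\xi_x-\beta^2/2}$ has $L^2$ norm at most $e^t$. Pairing it with $e^{\phi\cdot\xi-\|\phi\|_2^2/2}$ gives
$$\mathbb Ee^{\beta\sum_X\phi}\le e^{t+\|\phi\|_2^2/2}.$$
Rescale $\phi$ and use Markov's inequality. ∎

The next proposition removes the polynomial factor from $(\star)$ when a polygon is viewed from a typical vertex.

**Proposition 4.2.** *Fix $A\ge1$. Let $\mathcal P$ be a family of polygons with lengths in $[n,3n]$ and $w(\mathcal P)\ge e^{-(\log n)^A}$. There is a subfamily of one common length, and of weight at least $n^{-C}w(\mathcal P)$, with the following property. Choose $P$ uniformly from it, and translate a uniform vertex of $P$ to $0$. For each fixed $j\ge1$, all large $n$ and all $\phi\ge0$,*
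$$\sum_{\substack{0\in S\subset B_{\log n}\\ \#S=j+1}}\mathbb P(S\subset P)^2\le C^j,\tag{4.1}$$
$$\mathbb E\sum_{x\in P}\phi(x)\le C\|\phi\|_2+C\frac{(\log n)^{A+1}}n\|\phi\|_1.\tag{4.2}$$
*The constant $C$ does not depend on $A$ or $j$. The threshold for $n$ does not depend on $\mathcal P$ or $\phi$.*

*Proof.* **Step 1: necklaces.** Each polygon has extent at least $cn^{1/3}$ in some coordinate. After passing to a subfamily, we may take it to be the first.

At both the highest and the lowest level there is an edge perpendicular to $e_1$. We can make these edges parallel to $e_2$ by adding boundedly many vertices: push the edge outwards twice, and then push an outermost $e_1$-edge in direction $e_2$.

Losing a polynomial factor in weight, we may assume that the resulting polygons, called *beads*, are distinct and have a common length, which we rename $n$. We may also assume that there is one vector $s$, with $s_1\ge cn^{1/3}$, such that each bead lies in $\{0\le x_1<s_1\}$ and contains the edges $\{0,e_2\}$ and $s-e_1+\{0,e_2\}$. It suffices to prove (4.1) and (4.2) for beads.

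Put $T=(\log n)^{A+1}$ and $r_*=\lceil T^{100}\rceil$. A uniform bead takes each value with probability at most $e^T\mu^{-n}$. By $(\star)$, Lemma 4.1 applies to it with $t=CT$.

For independent uniform beads $P_i$, consecutive translates $is+P_i$ can be joined by exchanging their two adjacent edges for the other two sides of that unit square. Call the result a *necklace*. Let $\mathcal N$ be the vertex set of the bi-infinite necklace, rooted at a uniform vertex of $P_0$. For an independent copy $\mathcal N'$, set
$$I=\#(\mathcal N\cap\mathcal N'\cap B_{2r_*}),\qquad M_j=\mathbb E\binom{I-1}{j},\qquad\Gamma=1+\sqrt{M_{400}}.$$
Then $\mathbb P(I\ge y)\le C\Gamma^2y^{-400}$.

Suppose both necklaces have more than $r^{7/4}/2$ vertices in $B_r$, where $r\le r_*$. Some relative translate of these two vertex sets has at least $cr^{1/2}$ common points. Re-root both necklaces at such a point. By stationarity, re-rooting within $B_r$ increases the probability of an event by a factor at most $\#B_r$ for each necklace. Hence
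$$\mathbb P\big(\#(\mathcal N\cap B_r)>r^{7/4}/2\big)^2\le C\Gamma^2r^{6-200}.$$
Using also $\min(1,x)\le\sqrt x$, we obtain
$$\mathbb P\big(\#(\mathcal N\cap B_r)>r^{7/4}/2\big)+\mathbb P(I>r^{1/20})\le C\Gamma r^{-10}.\tag{4.3}$$

**Step 2: a dilute gas.** Let $U=[0,s_1)\times[0,n^{10})^2$ and $k=\lfloor T\,\#U/n^2\rfloor$, so that $n^{18}\le k\le n^{20}$. Take $k$ independent necklaces, with beads indexed by $0\le i<n^{100}$, and translate them by independent uniform points of $U$. Let $X$ be their union.

They lie in a deterministic tube of volume $V\asymp n^{100}\,\#U$. Their density is $\delta=kn/\#U\asymp T/n$, and
$$\delta^2V\asymp Tkn^{100}\ge n^{118}.$$
The translates $U+is$ are disjoint. So for each of these necklaces $X_a$, each $z$, and each increasing function $H\ge0$ of a set,
$$\mathbb E[H(X_a-z);z\in X_a]\le(\delta/k)\,\mathbb EH(\mathcal N).\tag{4.4}$$

By (4.4) and Lemma 4.1, the following hold with probability $1-o(1)$.

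- No cube of radius $r_*$ meets more than $200$ necklaces.
- Two beads from different necklaces share at most $T^2$ vertices.
- Each bead has at most $Tr^{3/2}$ vertices in any cube of radius $r\ge1$.

A cube of radius $r_*$ meets at most two beads of each necklace. So on this event Lemma 3.2 applies, and the least permissible values satisfy $m(z)\le T^{41}$.

We bound the expectation of $\sum_{z\in D}m(z)^4$ on this event. Points with a third necklace within distance $r_*$ contribute at most $C\delta^3Vr_*^7=o(\delta^2V)$. By (4.3) and (4.4), the other points contribute at most $C\Gamma\delta^2V$.

Let $Y=\sum e^{-\|x-y\|}$, summed over pairs of vertices of different necklaces. Then $\mathbb EY\le C\delta^2V$. So there is an event $G$ of probability at least $1/2$ on which the three listed properties hold and
$$\sum_{z\in D}m(z)^4+Y\le t:=C\Gamma\delta^2V.$$

**Step 3: turning the gas into one polygon.** On $G$, apply Lemma 3.2. This changes at most $Ct$ vertices, so the resulting polygons also satisfy $Y\le Ct$.

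We count the preimages of a given output. Each surgery box is recorded by a pair $(z,m)$ for which $z+B_{2m}$ meets two different output polygons. For given $m$, there are at most $Cte^{Cm}$ such $z$. Given $(z,m)$, the box and its original arcs have at most $e^{Cm^3}$ possibilities. Since $\sum m^4\le t$, the number of preimages is at most
$$e^t\prod_{m\ge1}\big(1+e^{Cm^3-m^4}\big)^{Cte^{Cm}}\le e^{C't}.$$

From each polygon, retain the maximal arc in $\{x_1\ge3s_1\}$ containing the part that comes from the beads $i\ge4$. The discarded edges lie in a region of volume $O(n^{21})$.

Extend the $2k$ ends of the retained arcs by about $5n^{30}$ steps in direction $-e_1$. Join them there by shortest paths, so as to form one closed curve. Apply Lemma 3.1 around these joins with $b=n^{30}$. The result is a single polygon in $B_{n^{102}}$. These last operations change $O(n^{90})=o(t)$ edges and have $e^{o(t)}$ preimages.

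Each input has probability at most $e^{Tkn^{100}}\le e^{Ct}$ times its weight. So, conditionally on $G$, each final polygon has probability at most $e^{Ct}$ times its weight. It differs from $X$ in at most $Ct$ vertices. Therefore $(\star)$ gives
$$\mathbb E\big[(1+\lambda)^{\#(X\cap X')}\mid G,G'\big]\le e^{Ct}.\tag{4.5}$$

**Step 4: detecting the gas.** Let $\psi\ge0$ be a function on the sets $S$ with $0\in S\subset B_n$ and $\#S=j+1$. Define
$$f(Z)=\sum_S\psi(S)\mathbf 1\{S\subset Z\},\qquad\kappa=\mathbb Ef(\mathcal N),\qquad Q=\sum_{z\in\text{tube}}\sum_S\psi(S)\prod_{x\in z+S}\varepsilon_x.$$
Under uniform signs,
$$\mathbf P_0(Q\ge y)\le C\exp\Big(-c\min\Big\{\frac{y^2}{(j+1)V\|\psi\|_2^2},\frac y\Theta\Big\}\Big)\tag{4.6}$$
holds in the following two cases.

- If $j=1$, it holds with $\Theta=\|\psi\|_1$. This is the Hanson–Wright inequality [14], since the matrix of $Q$ has squared Hilbert–Schmidt norm $V\|\psi\|_2^2$ and operator norm at most $\|\psi\|_1$.
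- If all the sets $S$ lie in $B_{2r_*}$, it holds with $\Theta=r_*^3\|\psi\|_1$. Group the $z$ into cubes of side $5r_*$, split the cubes into eight classes of independent terms, and apply Bernstein's inequality.

Suppose $\kappa\ge\delta\|\psi\|_1$. The $k$ sums $\sum_{z\in X_a}f(X_a-z)$ are independent. Each is at most $n^{101}\|\psi\|_1$ and has mean at least $n^{101}\kappa/2$. Since $k\delta\to\infty$, their total is at least $c\kappa\delta V$ with probability $1-o(1)$.

Let $\mathbf P_1$ be the law in Lemma 4.1(c), for $X$ conditioned on $G$. On $G$, each vertex lies in at most $200$ necklaces. So with probability $1-o(1)$, the mean of $Q$ given $X$ is at least $2y$, where $y=c\lambda^{(j+1)/2}\kappa\delta V$. Its conditional variance is at most $CVn^3\|\psi\|_1^2=o(y^2)$.

Thus $\mathbf P_1(Q\ge y)\to1$. By (4.5) and Lemma 4.1(c), $\mathbf P_0(Q\ge y)\ge e^{-Ct}$. Comparing with (4.6) gives
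$$\lambda^{(j+1)/2}\kappa\le C\sqrt{(j+1)\Gamma}\,\|\psi\|_2+C\Gamma\delta\Theta.\tag{4.7}$$
This also holds trivially if $\kappa<\delta\|\psi\|_1$.

Take $\psi(S)=\mathbb P(S\subset\mathcal N)$ for $S\subset B_{2r_*}$. Then $\kappa=\|\psi\|_2^2=M_j$. Also $\Gamma\delta\Theta\to0$, because $\Gamma$ and $\Theta$ are at most powers of $\log n$. Hence $M_j\le C^j\Gamma$.

For $j=400$ this says $(\Gamma-1)^2\le C\Gamma$, so $\Gamma\le C$. This proves (4.1). Finally, (4.7) with $j=1$ and $\psi(\{0,x\})=\phi(x)$ proves (4.2), since $\phi(0)\le\|\phi\|_2$. ∎

## 5. A stationary walk

By (1.1), Proposition 4.2 applies to the family of all $n$-edge polygons, for infinitely many $n$. Give the rooted polygon a uniform orientation, apply a uniform lattice symmetry, and take a subsequential limit of its step sequence.

We obtain a self-avoiding walk $(\gamma_i)_{i\in\mathbb Z}$ with $\gamma_0=0$ and stationary steps. Its law is invariant under lattice symmetries and time reversal. By subadditivity of entropy for the polygons, any $l$ consecutive steps of the limit have entropy at least $l\log\mu$. By (1.1), its entropy per step is exactly $\log\mu$.

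After decreasing $\lambda$, (4.1), convexity and Fatou's lemma give
$$\mathbb E(1+\lambda)^{\#(\gamma\cap\gamma')}<\infty,\qquad g(x):=\mathbb P(x\in\gamma)\in\ell^2(\mathbb Z^3).\tag{5.1}$$
So Lemma 4.1 applies to $\gamma$ with a constant $t$.

For an $l$-step walk $\sigma$, write
$$\nu(\sigma)=\mathbb P(\gamma[0,l]=\sigma),\qquad\operatorname{ex}(\sigma)=\log\frac{w(\sigma)}{\nu(\sigma)}.$$
From now on $N=2^J$ is large and $T=(\log N)^A$, where $A\ge3$ is a sufficiently large constant.

### Comparing probability and weight

**Lemma 5.1.** *Let $T\le l\le N$. Let $\mathcal F$ be a family of $l$-step walks with $\nu(\mathcal F)\ge N^{-10}$ and $\operatorname{ex}\ge a$ on $\mathcal F$. Then there is a family of polygons of weight at least $e^{2a-T}$, each obtained from two members of $\mathcal F$ by changing at most $T$ edges.*

*Proof.* Two independent samples lie in $\mathcal F$ and have the same endpoint with probability at least $N^{-24}$. By (5.1) and Lemma 4.1(b), outside an event of superpolynomially small probability they share at most $\log^2N$ vertices, and each has at most $r^{3/2}\log N$ vertices in any cube of radius $r\ge1$.

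Apply Lemma 3.2 to the closed curve they form, with $m(z)=\lceil\log^{40}N\rceil$ and $r_*=3m(z)$. The number of changed edges and the logarithm of the number of preimages are bounded by fixed powers of $\log N$. ∎

The polygons of length at most $3N$ have total weight $O(N)$. Also, (1.1) gives
$$\mathbb P(\operatorname{ex}(\gamma[0,l])>y)\le e^{C\sqrt l-y}.$$
Using Lemma 5.1 for $l\ge T$ and this bound for $l<T$, we get
$$\mathbb P(\operatorname{ex}(\gamma[0,l])>T)\le N^{-10}\qquad(l\le N).$$

Define
$$\Phi_i=-i\log\mu-\sum_{a=1}^i\log\mathbb P(\text{the observed $a$th step}\mid\text{all earlier steps}).$$
This process has stationary increments of mean zero. Markov's inequality for the likelihood ratio gives
$$\mathbb P\big(\Phi_b-\Phi_a>\operatorname{ex}(\gamma[a,b])+y\big)\le e^{-y}.\tag{5.2}$$

Let $\Delta=\max_{0\le a\le b\le N}(\Phi_b-\Phi_a)$. The last three tail bounds give $\mathbb E\Delta\le3T$. Moreover, $\Phi_b-\Phi_a\ge\Phi_N-2\Delta$ for $a\le b$, and $\mathbb E\Phi_N^-=\mathbb E\Phi_N^+\le\mathbb E\Delta$. Hence
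$$\mathbb E\max_{0\le a,b\le N}|\Phi_b-\Phi_a|\le9T.\tag{5.3}$$
Combining these estimates, with probability $1-o(1)$,
$$|\operatorname{ex}(\gamma[a,b])|\le T^2\qquad\text{for all }0\le a\le b\le N.\tag{5.4}$$

### Good scales

Let $K$ be a large power of $2$, to be fixed in Section 7. **Constants $c,C$ never depend on $K$.** Limits are taken as $N\to\infty$ with $K$ fixed.

A *scale* is a power $n$ of $K$ in $[N^{0.01},N^{0.99}]$. Put
$$g_n(x)=\mathbb P(x\in\gamma[0,2n]),\qquad\phi_n(x)=\mathbb P(x\in\gamma[n/T^3,2n]).$$
Let $\ell=U'-U$, where $U$ and $U'$ are uniform integers in $[0,n)$ and $[n,2n)$, independent of each other and of $\gamma$.

**Lemma 5.2.** *Along some sequence of $N$, there is $\eta_N\to0$ such that all but $o(J)$ scales satisfy*
$$\|\phi_n\|_2^2\le\eta_N/J,\qquad\mathbb P(\Phi_\ell\ge-1)\ge0.4.\tag{5.5}$$

*Proof.* Take $J=1000^i$ and set $a_i=\sum_x\mathbb P(x\in\gamma[N^{0.009},N])^2$. These time intervals are disjoint and $\gamma$ is self-avoiding, so $\sum_ia_i\le\|g\|_2^2$. Thus $a_i\log J\to0$ along a subsequence.

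Each time belongs to $O(\log J)$ of the intervals defining the $\phi_n$. So $\sum_n\|\phi_n\|_2^2\le Ca_i\log J\to0$, which gives the first assertion.

For the second, choose a uniform time in $[0,N)$. By (5.3), the integer part of $\Phi$ at that time has conditional entropy $O(\log J)$ given $\gamma$. Reveal the binary digits of the time from the highest down. By the chain rule, all but $O(\log J)$ digits carry conditional information at most $10^{-4}$ about this integer part.

For such a digit, Pinsker's inequality shows that the laws of $\lfloor\Phi\rfloor$ on the two halves of the corresponding dyadic block have mean total variation distance at most $0.1$. So an independent sample from the second half is at least as large as one from the first with probability at least $0.4$. Stationarity gives the claim. ∎

We keep $N$ in this sequence, and call the scales satisfying (5.5) *good*.

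At a good scale, a *connector* is $\gamma[0,\ell]$ conditioned on
$$\operatorname{ex}(\gamma[0,\ell])\ge-10,\qquad\ell\ge n/10,\qquad\phi_n(\gamma_\ell)\le100\|\phi_n\|_2^2/n.$$
Each value of $\ell$ has probability at most $1/n$, so $\mathbb P(\gamma_\ell=x,\ \ell\ge n/10)\le\phi_n(x)/n$. The last two conditions therefore remove probability at most $0.02$. By (5.2) and (5.5), the conditioning event has probability at least $1/3$.

A connector $\chi$ thus has a lattice-symmetric law and satisfies
$$\mathbb P(\chi=\sigma)\le\frac{Cw(\sigma)}n,\qquad\max_x\mathbb P(\chi\text{ ends at }x)\le\frac{C\eta_N}{Jn^2}.\tag{5.6}$$

### Vertices where connectors can be attached

For a large constant $m_0$, put
$$F_n(x)=m_0^{-7/4}\mathbf 1\{\|x\|\le m_0\}+10^5g_n(x)\mathbf 1\{\|x\|>m_0/5\}.$$
Define $F$ in the same way with $g$ in place of $g_n$. Then $F_n\le F$, and $\|F\|_2\to0$ as $m_0\to\infty$.

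A vertex $z$ of a walk $\sigma$ is *$n$-free in $\sigma$* if $\sum_{x\in\sigma}F_n(x-z)\le1$. This property passes to subwalks containing $z$, and to smaller $n$.

A walk is *regular* if the following holds for every good scale $n$ and every subwalk $\tau$ of length at most $10Kn$: among any $n$ consecutive vertices of $\tau$, at least $3n/4$ are $n$-free in $\tau$. Regularity is preserved by taking subwalks, by reversal and by lattice symmetries.

**Lemma 5.3.** *If $m_0$ is a sufficiently large constant, independent of $K$, then $\gamma[0,N]$ is regular with probability $1-o(1)$.*

*Proof.* Fix $m\ge0$ and let $\phi=F_n\mathbf 1\{\|\cdot\|\ge m\}$. We claim that with probability $1-o(1)$, for every good $n$, every subwalk $\sigma$ of length $l\in\{n-1,10Kn\}$ satisfies
$$\frac1l\sum_{x,y\in\sigma}\phi(y-x)\le C\big\|F\mathbf 1\{\|\cdot\|\ge m\}\big\|_2+o(1).\tag{5.7}$$

Write $\phi=\phi'+\phi''$ with both terms nonnegative, $\|\phi'\|_1\le Cn/T^3$ and $\phi''\le10^5\phi_n$. By Lemma 4.1(b) and (5.5), with probability $1-o(1)$ we have
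$$\sum_{x\in\gamma}\phi_n(x-\gamma_i)\le\eta_N^{1/3}$$
for all $0\le i\le N$ and all good $n$. This handles $\phi''$.

Now consider the $l$-step walks with $\operatorname{ex}\ge-T^2$ that violate (5.7) for $\phi'$. If they had probability at least $N^{-10}$, Lemma 5.1 would turn them into polygons of total weight at least $e^{-3T^2}$. The surgery reduces the normalized double sum by at most $CT\|\phi'\|_1/l=o(1)$. Apply (4.2) to these polygons, with exponent $2A+1$. Its last term is $o(1)$, so we get a contradiction once the constant and error term in (5.7) are large enough. A union bound and (5.4) prove the claim.

Next, on the event (5.4), consecutive subwalks satisfy $\nu(\sigma\sigma')\le e^{3T^2}\nu(\sigma)\nu(\sigma')$. By Lemma 4.1(a) and a union bound, with probability $1-o(1)$,
$$\#\big(\gamma[a,b]\cap(\gamma[b,b']+u)\big)\le T^3\qquad\text{for all }u\text{ and }0\le a\le b\le b'\le N.\tag{5.8}$$

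To check regularity, we may extend $\tau$ to length $10Kn$. Average $\sum_{x\in\tau}F_n(x-z)$ over $n$ consecutive vertices $z$, and split the sum into three parts.

- By (5.7) with $m=0$, the vertices $x$ among these same $n$ vertices contribute at most $1/10+o(1)$, if $m_0$ is large.
- By (5.7) for $\tau$, the terms with $\|x-z\|\ge m$ contribute at most $1/10+o(1)$, if $m=m(K)$ is large.
- By (5.8), the remaining terms contribute $o(1)$.

The average is therefore at most $1/4$. Markov's inequality finishes the proof. ∎

## 6. Gluing at bounded cost

Let $\mathcal U(n,l)$ be the family of regular walks of length at most $l$ whose endpoints are both $n$-free and are at distance at least $\log N$.

Let $\mathcal H(n)\subset\mathcal U(n,10Kn)$ consist of the walks in which every vertex after time $2n$ is more than $2m_0$ higher than the lowest vertex.

**Proposition 6.1.** *There is $C_0\ge1$, independent of $K$, such that for large $N$, good $n$ and $n\le l\le10Kn$,*
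$$w(\mathcal U(n,l))\le C_0l,\qquad w(\mathcal H(n))\le C_0\sqrt K\,n.$$

*Proof.* We concatenate many such walks and compare with (1.1). We may assume that the family in question is nonempty.

**The chain.** Let $r$ be a median of the norm of a connector's displacement $x$. By (5.6), $r\to\infty$. Let $\chi^-$ be a connector conditioned on $\|x\|\le r$ and $x_2\ge0$. Let $\chi^+$ be a connector conditioned on $x_2\ge r$. By symmetry, both have density at most $36$ with respect to $\gamma[0,\ell]$, and both satisfy (5.6).

A *piece* is sampled proportionally to $w$ from the family in question, conditioned to have nonnegative displacement in the second coordinate. This retains at least half the weight. For the second bound, we sample alternately from the reversals of $\mathcal H(n)$ and from $\mathcal H(n)$.

A *round* consists of three independent blocks: a piece, then $\chi^-$, then $\chi^+$. It has at most $l_*=15Kn$ vertices and increases $x_2$ by at least $r$. Call a concatenation of rounds *valid* if:

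1. consecutive blocks meet only within distance $m_0/5$ of their junction, and each has at most $m_0^{7/4}$ vertices within distance $m_0$ of it;
2. nonconsecutive blocks are at distance more than $2m_0$.

We claim that $M=N^2$ independent rounds are valid with probability at least $2^{-M-1}$.

**Local failures.** Because the endpoints of a piece are free, an adjacent connector meets it beyond distance $m_0/5$ from the junction with probability at most $36\cdot10^{-5}$. For two adjacent connectors, this probability is at most $36^2\sum_{\|x\|>m_0/5}g(x)^2$. A connector has too many vertices near a junction with probability at most $Cm_0^{-1/4}$. Fix $m_0$ so large that condition 1 fails with probability at most $0.005$ per round.

Two nonconsecutive blocks with a connector between them violate condition 2 with probability at most $Cl_*^2\eta_N/(Jn^2)=o(1)$, by (5.6). The only other case is two connectors separated by one piece. That piece has displacement $x$ with $\|x\|\ge\log N$, so the failure probability is at most
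$$C\sup_{\|x\|\ge\log N}\sum_{u\in B_{2m_0}}(g*g)(x+u).$$
This is $o(1)$, because $g\in\ell^2$.

**Collisions with the distant past.** Call a chain *light* if each slab $\{y\le x_2<y+r\}$ receives at most $10l_*\log N$ visits. Append two fresh rounds to a light chain. Condition on all the new blocks except the first $\chi^-$, whose displacement has $0\le x_2\le r$. By (5.6), the second new round comes within distance $2m_0$ of the old chain with probability at most
$$Cl_*^2\log N\cdot\frac{\eta_N}{Jn^2}=o(1).$$
So the second new round is involved in a violation with probability at most $0.01$.

Call a valid chain *viable* if a fresh round keeps it valid with probability at least $0.9$. The empty chain is viable. By the last estimate and Markov's inequality, a light viable chain remains viable after a fresh round with probability at least $0.8$.

Grow a chain by conditioning each new round on viability, and stop if the chain ceases to be light. Each round has density at most $2$ with respect to a fresh round.

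Fix a slab. The starting points of the rounds have $x_2$-gaps at least $r$, and there are at most two types of round. So the conditional expected numbers of visits to the slab sum to at most $4l_*$, whatever the history. Each round makes at most $l_*$ visits. The total number $L$ of visits therefore satisfies $\mathbb Ee^{L/l_*}\le e^8$.

At most $N^4$ slabs are relevant. By a union bound, the process completes $M$ rounds with probability at least $1/2$. This proves the claim.

**Counting.** By (5.6), the valid chains made from $\mathcal U(n,l)$ have total weight at least $(c\,w(\mathcal U(n,l))\,n^2)^M$.

The cubes of radius $m_0$ around the junctions are disjoint. Apply Lemma 3.1 in each, with $b=\lfloor m_0/4\rfloor$. This produces a self-avoiding walk and changes $O(M)$ edges.

For each junction, mark the time at which the arc through it enters its cube. Given the output and the marks, there are at most $C^M$ possible inputs. The marks have at most $(Cln^2)^M$ possibilities. By (1.1), all outputs together have weight $e^{o(M)}$. Hence $w(\mathcal U(n,l))\le Cl$.

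For $\mathcal H(n)$, consider a group of four blocks consisting of a reversed piece, two connectors and a piece. Suppose the marks at its two ends are given, and undo the surgeries there.

Despite the three inner surgeries, the group still has a vertex at most $2m_0$ above its original minimum height. By the definition of $\mathcal H(n)$, a lowest vertex of the group is therefore either within $Cn$ steps of the inner marks, or in one of the three inner cubes. In the latter case, one inner mark is at a vertex within distance $2m_0$ of it. Either way, the three inner marks have at most $Cn^3$ possibilities.

The marks thus have at most $C\cdot Kn\cdot n^2\cdot n^3$ possibilities for every two rounds. The same comparison gives $w(\mathcal H(n))^2n^4\le CKn^6$. ∎

## 7. The contradiction

The bound on $\mathcal H(n)$ is an analogue of the classical square-root law for a random walk to stay positive. We use it, through a ladder decomposition, to bound the displacement.

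Let $\operatorname{osc}(\sigma)$ be the maximum height of $\sigma$ minus its minimum height. For a good scale $n$, define
$$G_n(h)=\frac1n\sum_{\sigma\in\mathcal U(n,10n)}w(\sigma)e^{h\operatorname{osc}(\sigma)}.$$
Then $G_n(0)\le10C_0$. Call $h\ge0$ *admissible at $n$* if $G_n(h)\le100C_0$.

We will repeatedly cut walks as follows. Divide the times of a regular walk into *windows* $[an,(a+1)n)$, and select $j$ complete windows. Suppose that the walk has length at most $10Kn$, or that all its complete windows are selected. Then there are at least $(n/2)^j$ ways to cut once in each selected window so that:

- each cut point is $n$-free in both adjacent pieces;
- each cut point is at distance at least $\log N$ from the previous one and from both endpoints.

Indeed, regularity supplies $3n/4$ choices in each window, and the distance condition excludes $O(\log^3N)$ of them. Weights multiply under cutting, and the pieces determine the walk and its cuts.

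**Lemma 7.1.** *Fix $K$ sufficiently large, and then let $N$ be large. Let $n<n'$ be good scales, and let $h\le N^{-0.01}$ be admissible at $n$.*

(a) *The value $c(n/n')h$ is admissible at $n'$.*

(b) *If $n'=Kn$, then $K^{-0.55}h$ is admissible at $n'$.*

*Proof.* (a) Cut each walk of $\mathcal U(n',10n')$ in every complete window. The pieces lie in $\mathcal U(n,10n)$, and $\operatorname{osc}$ is subadditive. So $G_{n'}(h)\le C^{n'/n}$. Hölder's inequality gives
$$G_{n'}(\theta h)\le(10C_0)^{1-\theta}C^{\theta n'/n}.$$
Take $\theta=cn/n'$.

(b) We work in $\mathcal U(n,10Kn)$, which contains $\mathcal U(n',10n')$. Let $d(\sigma)$ be the final height minus the minimum height, and put $\theta=2K^{-0.55}$. The oscillation is the sum of $d(\sigma)$ and the same quantity for the reflected walk. By Cauchy–Schwarz, it suffices to prove
$$\sum_{\sigma\in\mathcal U(n,10Kn)}w(\sigma)e^{\theta hd(\sigma)}\le100C_0Kn.\tag{7.1}$$

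Let $f(t)$ be the minimum height from time $t$ onwards, extended as a constant after the end of the walk. It is nondecreasing, and its total increase is $d(\sigma)$. Its increase over a time interval is at most the oscillation of that subwalk.

Call window $a$ a *ladder window* if $f((a+1)n)-f(an)>2m_0$. Let $\mathcal L_k$ be the set of walks with exactly $k$ ladder windows. We prove two estimates:
$$\sum_{\sigma\in\mathcal L_k}w(\sigma)e^{hd(\sigma)}\le nK^{C(k+1)},\tag{7.2}$$
$$w(\mathcal L_k)\le CKn\,e^{-ck/\sqrt K}\qquad(k\ge K^{0.52}).\tag{7.3}$$

For (7.2), specify the ladder windows and the number of complete windows. There are at most $(10K+1)^{k+1}$ choices. Cut in each ladder window and in its two neighbours, whenever these are complete.

The pieces covering ladder windows have length at most $2n$. Each contributes at most $100C_0n$, including the factor $e^{h\operatorname{osc}}$. Each other piece contributes weight at most $10C_0Kn$. The total increase of $f$ over these other pieces is at most $2m_0(10K+1)$, which contributes a factor $1+o(1)$. There are at most $3k$ cuts, each with at least $n/2$ choices. This proves (7.2).

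For (7.3), there are at least $(k-1)/2$ ladder windows with positive indices of the same parity. Choose $j$ of them, and cut in the window preceding each.

Every piece after the first belongs to $\mathcal H(n)$. Indeed, a piece starting in window $a-1$ visits height $f(an)$, while after its first $2n$ steps it stays at height at least $f((a+1)n)>f(an)+2m_0$. Proposition 6.1 gives
$$w(\mathcal L_k)\Big(\frac k{3j}\Big)^j\Big(\frac n2\Big)^j\le10C_0Kn\,(C_0\sqrt K\,n)^j.$$
Taking $j=\lfloor k/(20C_0\sqrt K)\rfloor$ proves (7.3).

By Hölder's inequality and (7.2), the walks with $k\le K^{0.52}$ contribute to (7.1) at most
$$(10C_0Kn)^{1-\theta}\big(nK^{CK^{0.52}}\big)^\theta\le20C_0Kn,$$
for large $K$. By (7.2) and (7.3), the remaining walks contribute at most
$$CKn\sum_{k>K^{0.52}}\exp\big(-ckK^{-1/2}+CkK^{-0.55}\log K\big).$$
This is at most $Kn$ for large $K$, which proves (7.1). ∎

**Proof of Theorem 2.** Fix $K$ as in Lemma 7.1. The smallest good scale is $n_0=N^{0.01+o(1)}$, and $1/(10n_0)$ is admissible there.

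Pass through the good scales in increasing order. Use Lemma 7.1(b) when their ratio is $K$, and (a) otherwise. Only $o(J)$ scales are not good, so the uses of (a) cost a total factor $N^{o(1)}$. At the largest good scale $n=N^{0.99-o(1)}$, we obtain an admissible value
$$h\ge N^{-0.01-0.55\cdot0.98-o(1)}\ge N^{-0.56}.$$

On the other hand, (5.1) and Cauchy–Schwarz give $\mathbb E\#(\gamma\cap B_r)\le Cr^{3/2}$. By stationarity, $\gamma[N/4,3N/4]$ therefore has diameter at least $N^{0.6}$ with probability $1-o(1)$. By symmetry, its height oscillation is at least $N^{0.6}$ with probability at least $1/3-o(1)$.

Let $\mathcal F$ be the family of regular $N$-step walks that have this last property and satisfy (5.4). By Lemma 5.3, $\nu(\mathcal F)\ge1/4$. Hence $w(\mathcal F)\ge e^{-T^2}/4$.

Cut each walk of $\mathcal F$ in every complete window at scale $n$. The interior pieces belong to $\mathcal U(n,10n)$, and their oscillations sum to at least $N^{0.6}$. Each end piece has $\operatorname{ex}\le T^2$, so its possible values have total weight at most $Ne^{T^2}$. Since $h$ is admissible,
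$$\tfrac14e^{-T^2}e^{hN^{0.6}}\le N^2e^{2T^2}C^{N/n}.$$
The logarithm of the left side is at least $N^{0.04}-O(T^2)$. The logarithm of the right side is at most $N^{0.01+o(1)}$. This contradiction refutes $(\star)$. ∎

**Proof of Theorem 1.** Combine Theorem 2 with Proposition 2.2. ∎
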